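\documentclass[10pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\sphere}{\mathbb{S}^3}
\newcommand{\PP}{\mathcal{P}}
\setlist[enumerate]{label=(\roman*)}

\title{Almost all non-integer slopes are characterising for every knot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every knot in $\sphere$ has only finitely many non-integer non-characterising slopes. This settles a conjecture of McCoy, whose half-integer case was open. The main step bounds the volume of a hyperbolic knot $K$ in terms of the volume of a non-integer hyperbolic surgery $\sphere_K(p/q)$ and the ratio $g(K)/|p|$.
\end{abstract}

\maketitle

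\section{Introduction}

Let $K\subset\sphere$ be a knot with exterior $\sphere_K$, and let $\sphere_K(p/q)$ be the result of Dehn surgery of slope $p/q$. The slope is \emph{characterising} for $K$ if no other knot has a $p/q$-surgery which is orientation-preservingly homeomorphic to $\sphere_K(p/q)$.

Every slope is characterising for the unknot \cite{KMOS}. Lackenby showed that every knot has infinitely many characterising slopes \cite{La19}. Sorya showed that all slopes with $|q|$ large enough are characterising \cite{So}, and Sorya and Wakelin made this bound effective \cite{SW}. In the other direction, some knots have no integer characterising slopes \cite{BM}, and every rational number is non-characterising for some knot \cite{HPW}.

McCoy conjectured that, for a fixed knot, only the integers can supply infinitely many non-characterising slopes \cite[Conjecture 1.1]{Mc}. He proved that only finitely many slopes with $|q|\geq3$ are non-characterising. For $|q|=2$, he obtained the same conclusion under a condition on knot Floer homology which holds for thin knots and L-space knots. The conjecture was also known for torus knots \cite{McT} and composite knots \cite{So}. We prove it in general.

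\begin{theorem}\label{main}
For every knot $K\subset\sphere$ there is a constant $\mathcal{C}(K)$ such that if $|q|\geq2$ and $|p|+|q|>\mathcal{C}(K)$, then $p/q$ is a characterising slope for $K$.
\end{theorem}

The examples above show that the condition $|q|\geq 2$ is necessary and that the constant must depend on $K$. Our proof uses compactness, and does not give a value for $\mathcal{C}(K)$.

\subsection{Bounding the volume}

Suppose that $\sphere_K(p/2)\cong\sphere_{K'}(p/2)$ with $p$ large. The strategy of \cite{Mc} is to deduce from Heegaard Floer homology that $g(K')=g(K)$. We only ask Floer homology for a much weaker estimate.

\begin{proposition}\label{genus}
For every knot $K$ there is a constant $C$ such that if $p\geq C$ and $\sphere_K(p/2)\cong\sphere_{K'}(p/2)$, then $g(K')\leq Cp$.
\end{proposition}

This does not force the slope $p/2$ to be long on $K'$, so the usual hyperbolic Dehn filling estimates do not apply. The following theorem replaces them.

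\begin{theorem}\label{volume}
For every $V$ there is a $V'$ with the following property. Let $K$ be a hyperbolic knot and let $p/q$ be a slope with $|q|\geq2$ and $g(K)\leq V|p|$.

If $\sphere_K(p/q)$ is hyperbolic with volume at most $V$, then $\sphere_K$ has volume at most $V'$.
\end{theorem}

To prove this, we take a geometric limit of counterexamples, based at the cusp. Work of Baker, Gordon and Luecke \cite{BGL} gives control over the ends of the limit. We show that a Dehn filling can destroy an unbounded amount of volume only if it creates certain spheres, discs or annuli. The meridian must create them, since it yields $\sphere$. We then show that a slope at distance at least two from the meridian cannot create them as well.

\subsection{Outline}
Section \ref{prelim} collects the results we use. Section \ref{limit} describes the geometric limit, and Section \ref{goodsec} compares its two fillings. Section \ref{volsec} proves Theorem \ref{volume}. Section \ref{charsec} proves Proposition \ref{genus} and Theorem \ref{main}.

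\section{Preliminaries}\label{prelim}

All 3-manifolds are orientable. We write $\Delta(\alpha,\beta)$ for the distance between slopes, and $\chi_-(P)$ for the sum of $\max\{0,-\chi\}$ over the components of a surface $P$. A \emph{meridian} of a 3-manifold is an essential simple curve in its boundary which bounds a disc. We pass to subsequences without comment.

\subsection{Dehn filling}

\begin{theorem}[{\cite{Wu}, \cite[Theorem 2.4.3]{CGLS}}]\label{wu}
Let $N\not\cong T^2\times I$ be irreducible, let $T\subset\partial N$ be a torus and let $S\subset\partial N\setminus T$ be a connected incompressible surface. Let $\alpha,\beta$ be slopes on $T$ with $\Delta(\alpha,\beta)\geq2$.
\begin{enumerate}
\item If no incompressible annulus joins $S$ to $T$, then $S$ is incompressible in $N(\alpha)$ or in $N(\beta)$.
\item If such an annulus has slope $\alpha$ on $T$, then $S$ is incompressible in $N(\beta)$.
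\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{Ga,Sc89,La97,La03}]\label{sutured}
Let $M$ be a finite-volume hyperbolic manifold with at least three cusps, and let $\alpha,\beta$ be slopes on a cusp $T$ with $\Delta(\alpha,\beta)\geq2$. Suppose that $M(\alpha)$ is reducible, or contains an annulus which joins two different boundary tori and has algebraic intersection zero with the core of the filling.
\begin{enumerate}
\item If an essential surface $P\subset M$ meets $T$ in $t$ curves of slope $\beta$, then $-\chi(P)\geq2t$.
\item Given any triangulation of $M(\beta)$, the core of the filling can be isotoped to meet each tetrahedron in a tangle from a universal finite list.
\end{enumerate}
\end{theorem}

In Lackenby's terminology, $\alpha$ is exceptional or norm-exceptional. Gabai's sutured hierarchy then ends with at least two sutures of slope $\alpha$ around $T$, and (i) is the index inequality for the parameterising surface $P$, as in \cite{La97}. Part (ii) is the main result of \cite{La03}.

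\subsection{Graph manifolds}

Suppose that a boundary torus of a Seifert piece is filled along a projectively convergent sequence of distinct slopes. Call the torus \emph{aligned} if the limit is the fibre. If it is not aligned, the distances from the fibre tend to infinity.

\begin{lemma}\label{graph}
Let $\Sigma$ be a connected graph manifold with incompressible boundary. Form $\Sigma_n$ by filling some, but not all, of its boundary tori along such sequences. Suppose that no JSJ piece has two aligned tori.

Then, along a subsequence, $\Sigma_n$ is irreducible, the fibres on $\partial\Sigma_n$ are essential in $\Sigma_n$, and either $\partial\Sigma_n$ is incompressible or the $\Sigma_n$ are solid tori with distinct meridians. If these meridians stay at bounded distance from their projective limit, then only one torus was filled.
\end{lemma}

\begin{proof}
This is clear for $T^2\times I$. Otherwise, fill the JSJ pieces one at a time. We show inductively that whenever a piece becomes a solid torus, its meridians converge to its fibre without being equal to it. They then do not converge to the fibre of the next piece.

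A piece can become a solid torus only if all but one of its boundary tori are filled and at most one exceptional fibre results. So some filling has distance one from the fibre. By induction this occurs on an aligned torus, and there is only one of these. Exactly one Seifert invariant is therefore unbounded, so the meridians converge to the fibre. The piece is either a cable space, or has one further filled torus whose multiplicity tends to infinity. In the latter case the distance from meridian to fibre tends to infinity.
\end{proof}

\subsection{Hyperbolic geometry}

We use two standard estimates for maps of a compact surface $P$.

\begin{lemma}\label{area}
\begin{enumerate}
\item Let $M$ be complete with pinched negative curvature, and let $\mathcal H$ be a union of cusps and Margulis tubes which are a definite distance apart. Let $l$ be the length of $\partial P$ outside $\mathcal H$. Then $P\to M$ is homotopic rel $\partial P$ to a map whose area outside $\mathcal H$ is at most $C(\chi_-(P)+l)$.
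\item Let $G_1,\dots,G_m$ be graphs of bounded length in the thick part of a hyperbolic manifold, with disjoint $1$-neighbourhoods. They can be homotoped in these neighbourhoods so that $\sum|P\cap G_i|$ is at most $C$ times the area of $P$ there, with $C$ independent of $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), homotopies inside $\mathcal H$ cost nothing. So with area $O(l)$ we can move each boundary curve to a cusp, a point or a piecewise geodesic, with $O(l)$ corners in total. Now straighten a triangulation and apply Gauss--Bonnet. For (ii), average over small perturbations.
\end{proof}

For a hyperbolic 3-manifold $Z$, let $Z^0$ be the complement of its cusp neighbourhoods. A \emph{degenerate} end of $Z^0$ has a neighbourhood $S\times[0,\infty)$ and an ending lamination $\ell$ on $S$. Curves on $S$ are \emph{deep} if they are close to $\ell$ in the union of the curve complex and its boundary. Curves disjoint from deep curves are deep, as are curves with small intersection number with a given transverse measure on $\ell$.

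\begin{theorem}\label{ends}
Let $Z$ be a hyperbolic 3-manifold of infinite volume, with $\pi_1(Z)$ not necessarily finitely generated.
\begin{enumerate}
\item {\rm\cite{Ag04,CG,Ca96}} Suppose that closed geodesics exit an end of $Z^0$ and have powers conjugate into one finitely generated subgroup. Then the end is degenerate. An essential surface without accidental parabolics is quasi-Fuchsian or cuts off a product neighbourhood of a degenerate end.
\item {\rm\cite{Bo,Ca93}} Curves converging to an ending lamination are eventually homotopic, within the end, to closed geodesics which exit it.
\item {\rm\cite{NS}} Let $H$ be a pared manifold with ending laminations assigned to some of its free sides. Suppose that none is a limit of meridians, and that $H$ is not an $I$-bundle whose horizontal boundary carries laminations invariant under the bundle involution. Then $H$ has a hyperbolic structure with these laminations and with all other ends geometrically finite.
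\item {\rm\cite{BCM}, \cite[Appendix]{Mj}} Degenerate ends with the same ending lamination have bi-Lipschitz homeomorphic neighbourhoods.
\end{enumerate}
\end{theorem}

\subsection{Subsurface projections}

We use subsurface distances $d_F$, hierarchies and the bounded geodesic image theorem from \cite{MM}, together with the classification of holes for the disc complex.

\begin{theorem}[{\cite[Sections 10--12]{MS}}]\label{holes}
Let $V$ be irreducible and let $S\subset\partial V$ be a connected compressible surface, none of whose boundary curves bounds a disc. Suppose that every meridian in $S$ meets an essential subsurface $F$, and that their projections to $F$ have sufficiently large diameter. Then $F$ is not an annulus, and one of the following holds.
\begin{enumerate}
\item Every meridian projects within bounded distance of a meridian contained in $F$.
\item $F$ is incompressible and is a horizontal boundary component of an $I$-bundle in $V$. The horizontal boundary and some vertical boundary annulus lie in $S$. Every meridian projects within bounded distance of the boundary of a vertical rectangle.
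\end{enumerate}
\end{theorem}

\section{The geometric limit}\label{limit}

Until the end of Section \ref{volsec}, suppose that Theorem \ref{volume} fails. We then have hyperbolic knot exteriors $X_n$ with volumes tending to infinity, and slopes $p_n/q_n$ satisfying its hypotheses for a fixed $V$. By the J\o rgensen--Thurston theorem, we may assume that the surgeries $Y_n$ are fillings of a fixed finite-volume manifold $M$, possibly closed, along slopes whose lengths tend to infinity.

The slope $p_n/q_n$ has bounded length \cite{FKP}, and so does $1/0$. Hence the $X_n$, based on their cusp tori, converge to a manifold $Z$ of infinite volume with a cusp torus $T$. There are fixed slopes $\mu,\gamma$ on $T$ with
\[X_n(\mu)=\sphere,\qquad X_n(\gamma)=Y_n,\qquad\Delta(\mu,\gamma)\geq2.\]
Each compact subset of $Z^0$ embeds almost isometrically in $X_n$ for large $n$, with $\partial Z^0\setminus T$ going to boundaries of Margulis tubes. On each torus of $\partial Z^0\setminus T$, we may assume that the meridians of these tubes are distinct and converge projectively. We call them the \emph{filling slopes}.

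Let $\psi_n\in H^1(X_n;\mathbb R)$ be the class of a Seifert surface divided by $p_n$. The genus hypothesis and Lemma \ref{area} show that $\psi_n$ is bounded on each fixed loop, and they bound the sum of $|\psi_n|$ over well-separated loops of bounded length in the thick part. So $\psi_n$ converges to a class $\psi\in H^1(Z;\mathbb R)$ such that:
\begin{itemize}
\item $\psi(\gamma)=1$;
\item $\psi$ vanishes on the limit of each sequence of filling slopes;
\item $\psi(c_j)\to0$ for loops $c_j$ of bounded length in the thick part which leave every compact set.
\end{itemize}

\subsection{The ends of the limit}

A triangulation has \emph{width} at most $w$ if its tetrahedra can be ordered so that each initial segment shares at most $w$ faces with the rest. Bounded Heegaard genus implies bounded width: triangulate the compression bodies in a fixed way and realise the gluing map by layering tetrahedra.

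\begin{lemma}\label{width}
There are links $L_n\subset X_n$, possibly empty and with each component homotopic to a closed geodesic, whose exteriors have triangulations of bounded width.
\end{lemma}

\begin{proof}
We drop the index $n$. As a filling of $M$, the manifold $Y$ has bounded Heegaard genus. An incompressible surface of bounded genus in $Y$ can be isotoped into $M$, since the filling slopes are long \cite[Theorem 5.1]{Ag00}. There are finitely many such surfaces in $M$. So each cuts $Y$ into two pieces of bounded Heegaard genus.

Suppose first that $X$ contains an essential surface $F$ with bounded $\chi_-$ and with boundary slope $\mu$ or $\gamma$. Compress the frontier of a neighbourhood of $F\cup T$ outwards as far as possible, and fill in balls. Each remaining surface $S$ is essential in $X$ and compresses in $\sphere$. Since $S$ misses $F$, any annulus from $S$ to $T$ has the slope of $F$. By Theorem \ref{wu}, the surface $S$ is incompressible in $Y$. The pieces cut off by these surfaces therefore have bounded Heegaard genus, and so does $X$.

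Now suppose that there is no such $F$. If a minimal genus splitting of $Y$ is strongly irreducible, then the surgery core has bounded bridge number with respect to it \cite[Corollary 1.1]{BGL}, so $X$ again has bounded Heegaard genus. Otherwise $Y$ contains an incompressible surface $S$ of bounded genus \cite{CaG}. The core can be isotoped to meet $S$ a bounded number of times \cite[Appendix]{BGL}. As there is no $F$, we may take $S\subset X$, and no annulus joins $S$ to the slope $\mu$.

Write $X=X'\cup_SY'$ with $T\subset X'$. Then $S$ has a compressing disc $D$ in $X'(\mu)$. Choose a curve $J$ which fills $S$ together with $\partial D$ and is not an end of an essential annulus in $Y'$. Let $L$ consist of $\partial D$ and a copy of $J$ pushed into $Y'$.

An essential torus in $X\setminus L$ cannot cross the product region between the two components. So it would give an essential annulus in $X'$ with both ends parallel to $\partial D$. Then either $\sphere$ would have a lens space summand, or the unknot $\partial D$ would be parallel to a non-meridional slope on $T$. Both are impossible, so $X\setminus L$ is hyperbolic. Its $\mu$-filling is reducible, and $Y\setminus L$ has bounded Heegaard genus. Apply Theorem \ref{sutured}(ii) to a triangulation of $Y\setminus L$ of bounded width.
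\end{proof}

\begin{lemma}\label{thin}
The manifold $Z^0$ has countably many ends, and each has a basis of neighbourhoods whose frontiers have bounded $\chi_-$. Moreover, there is an $R$ such that every $R$-ball centred in the thick part carries a non-elementary subgroup.
\end{lemma}

\begin{proof}
Straighten the triangulation of Lemma \ref{width} in $X_n$, sending its boundary tori to the cusp and to closed geodesics. Adding the tetrahedra in order, each one gradually, gives a path of integral 3-chains with boundaries of bounded area. Their multiplicity functions run from $0$ to $1$.

Triangulate the thick part of $Z$ with bounded geometry, and let $\mathcal G$ be the dual graph. Given a finite subgraph, transfer it to some $X_n$, and colour a tetrahedron black when the multiplicity is positive on at least half of it. By the relative isoperimetric inequality, boundedly many edges are bichromatic at any time, and boundedly many vertices change colour at once. So there is a $w$ such that every finite subgraph can be recoloured from white to black, one vertex at a time and with reversals allowed, with at most $w$ bichromatic edges throughout.

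We now use the argument of Parsons \cite{Pa}. If a tree has three disjoint branches at a vertex, each requiring $m$ bichromatic edges, then it requires $m+1$. Indeed, consider the period from the last time two branches are white until two are next black. Some branch changes from white to black during this period, while the rest of the tree is not monochromatic. Thus $\mathcal G$ contains no subdivision of a deep ternary tree.

A graph with uncountably many ends contains such subdivisions. By Halin's grid theorem, so does a graph with an end containing arbitrarily many disjoint rays; see \cite[Chapter 8]{Di}. So there are countably many ends, and by Menger's theorem each is cut off arbitrarily far out by boundedly many edges. Such a cut gives a surface of bounded complexity in the thick part, which we complete along the boundaries of the tubes. Finally, the thick part of a large ball with elementary group contains a deep tree.
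\end{proof}

\subsection{Cores}

The next proof adapts the shrinkwrapping idea of Calegari and Gabai \cite{CG}.

\begin{lemma}\label{section}
Let $\mathcal E$ be a non-degenerate end of $Z^0$ and let $Q\subset Z^0$ be compact. Then $\mathcal E$ has a neighbourhood disjoint from $Q$ whose frontier components are essential, have no accidental parabolics, and have convex cores disjoint from $Q$.
\end{lemma}

\begin{proof}
By Lemma \ref{thin}, there are disjoint closed geodesics $\delta_1,\delta_2,\dots$ exiting $\mathcal E$. Perturb them to be simple. For every finite union $\Lambda$ of them, $Z\setminus\Lambda$ has a complete metric of pinched negative curvature which is unchanged away from $\Lambda$ \cite[Section 5]{Ca93}, \cite{Ag02}.

A \emph{hull} of $\Lambda$ is a connected submanifold of $Z^0$ with compact frontier which contains $\Lambda$ and misses a neighbourhood of $\mathcal E$. Its complexity is the sum of $4\chi_-(S)-|\partial S|$ over the frontier components $S$ with $\chi(S)<0$. This decreases when such a component is compressed, or is surgered along an annulus joining a non-peripheral curve to $\partial Z^0$. Once $\Lambda$ has two components, frontier components with $\chi\geq0$ cut off compact regions outside the hull, and we fill these in.

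Let $y(\Lambda)$ be the least complexity of a hull. It is monotone in $\Lambda$, and bounded by Lemma \ref{thin}. Pass to a subsequence of the $\delta_i$ for which its supremum $y^*$ is as small as possible. There is a finite $\Lambda$ such that every partition of $\Lambda$ into two parts has a part with $y=y^*$. Otherwise K\"onig's lemma would give an infinite subsequence with smaller supremum.

For large $j$, let $V_j$ be a minimal hull of $\delta_1\cup\dots\cup\delta_j$. A compression or annulus surgery of its frontier in $Z^0\setminus\Lambda$ would give hulls of complexity less than $y^*$ for both parts of some partition of $\Lambda$. So the frontier is incompressible in $Z^0\setminus\Lambda$, and has no accidental parabolics at cusps of $Z$.

Consider the simplicial ruled representatives of its components in $Z\setminus\Lambda$. Along a subsequence, each component is either \emph{near}, meaning that some representative meets a fixed compact subset of $Z^0$, or \emph{far}, meaning that all representatives leave every compact set. By the bounded diameter lemma \cite{Bo,Ca93}, the near components are homotopic into a fixed compact subset of $Z^0$. Every non-peripheral simple curve on a far component has its geodesic where the metric is unchanged. So far components are incompressible and without accidental parabolics in $Z$ itself. Their convex cores leave every compact set, by the filling theorem \cite{Ca96} and the bounded diameter lemma.

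Fix $i$ large, and then take $j$ much larger. No power of $\delta_i$ is conjugate into a near component, by Theorem \ref{ends}(i), or into a far one. Homotope the near components into their compact set, and isotope the far ones off a much larger compact set containing $Q\cup\delta_i$ \cite{FHS}. These homotopies have degree zero over $\delta_i$, since otherwise a power of $\delta_i$ would lift to one of their tracks. So the resulting cycle still has intersection number one with rays from $\delta_i$ to $\mathcal E$. Near $\mathcal E$ only the far components contribute, so they separate $Q$ from $\mathcal E$.
\end{proof}

\begin{definition}
A \emph{core} is a compact connected submanifold $N\subset Z^0$ containing $T$, each of whose frontier components, or \emph{sides}, is of one of two kinds. A \emph{degenerate side} cuts off a product neighbourhood of a degenerate end. A \emph{quasi-Fuchsian side} is essential, geometrically finite and without accidental parabolics.
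\end{definition}

Degenerate sides may be compressible. Nevertheless, a core is $\pi_1$-injective in $Z$ and is pared by $N\cap\partial Z^0$.

\begin{proposition}\label{cores}
Every compact $Q\subset Z^0$ lies in a core whose quasi-Fuchsian sides have convex cores disjoint from $Q$.
\end{proposition}

\begin{proof}
Assume that $Q$ is connected and contains $T$. Choose an end of maximal Cantor--Bendixson rank. Remove a product neighbourhood if it is degenerate, and a neighbourhood from Lemma \ref{section} otherwise. Repeat with the remaining ends, avoiding the previous frontiers. Since the space of ends is countable and compact, the process stops. The remaining component containing $Q$ is a core, by Theorem \ref{ends}(i).
\end{proof}

\section{Comparing the two fillings}\label{goodsec}

Fix a core $N$ and put $\PP=(N\cap\partial Z^0)\setminus T$. Let $\alpha\in\{\mu,\gamma\}$.

\begin{definition}
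The slope $\alpha$ is \emph{compressing} if $N(\alpha)$ is reducible, or $\PP$ or a quasi-Fuchsian side compresses in $N(\alpha)$, or some ending lamination is a limit of meridians of $N(\alpha)$.

Otherwise, JSJ theory splits $(N(\alpha),\PP)$ along annuli and tori into Seifert pieces and pared pieces. We include collars of $\PP$ and of the splitting surfaces among the Seifert pieces. The slope is \emph{folded} if some pared piece is an $I$-bundle whose horizontal boundary consists of degenerate sides, with ending laminations invariant under the bundle involution. It is \emph{cancelling} if some Seifert piece contains two aligned tori of $\PP$. It is \emph{good} if it is not compressing, folded or cancelling.
\end{definition}

\begin{proposition}\label{good}
At least one of $\mu$ and $\gamma$ is good for $N$.
\end{proposition}

\subsection{Two estimates}

A \emph{small surface} $E\subset N(\alpha)$ is a reducing sphere, a compressing disc, or, when $N(\alpha)$ is irreducible, an incompressible annulus with non-parallel boundary curves. Call it \emph{null} unless it is an annulus with non-zero algebraic intersection with the surgery core. Let $t(E)$ be the least number of intersections with the surgery core among small surfaces of the same type with the same boundary. In intersection numbers $i(\cdot,\cdot)$ we ignore intersections on tori of $\PP$.

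\begin{lemma}\label{key}
Let $\{\alpha,\beta\}=\{\mu,\gamma\}$, and let $E\subset N(\alpha)$ and $E'\subset N(\beta)$ be small surfaces with $E$ null. Suppose that each boundary curve lies in $\PP$, is sufficiently deep, or lies on a quasi-Fuchsian side. Suppose also that no essential annulus in $N$ has both ends parallel to curves of the last kind. Then
\[1\leq t(E')\leq i(\partial E,\partial E').\]
\end{lemma}

\begin{proof}
Let $L$ and $L'$ consist of the curves of $\partial E$ and $\partial E'$ which are not parallel into $\PP$. Add deep curves to $L$, without creating intersections, until it meets every degenerate side. By Theorem \ref{ends}(ii) and the hypotheses, the complement of $L$ in the sides is incompressible, and no essential annulus in $N$ has both ends among $L$, $L'$, $\PP$ and $T$. In particular $t(E')\geq1$.

Double $N$ along its sides, inserting a collar. Drill out $L$ at one level of the collar and $L'$ at a later level, drilling common curves only once. From the mirror copy of $N$, drill a link of at least two components whose exterior is irreducible, $\partial$-irreducible, atoroidal and anannular \cite{My}. The result $\widehat N$ is irreducible with toroidal boundary. An essential torus could be pushed off the mirror copy, and would then give one of the annuli just excluded. So $\widehat N$ is hyperbolic, and $E$ shows that $\widehat N(\alpha)$ satisfies the hypothesis of Theorem \ref{sutured}.

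Extend $E'$ vertically to the drilled copy of $L'$. It meets the drilled copy of $L$ in $i=i(\partial E,\partial E')$ points. Puncture it there and at the surgery core, and compress as far as possible, each time keeping a small surface with the same boundary. We obtain an essential surface $P\subset\widehat N$ with $t\geq t(E')$ boundary curves on $T$. By Theorem \ref{sutured}(i), $2t\leq-\chi(P)\leq t+i$.
\end{proof}

Write $|c|$ for the length of a multicurve in a fixed hyperbolic metric on the sides.

\begin{lemma}\label{linear}
Let $S$ be one degenerate side or two homeomorphic degenerate sides. Let $P_j\subset N$ be incompressible and $\partial$-incompressible surfaces with boundary in $S\cup T$. Suppose that they meet each component of $S$ in curves converging to its ending lamination. Then $|P_j\cap S|\leq C\chi_-(P_j)$ for a constant $C$ and all large $j$.
\end{lemma}

\begin{proof}
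The surface $S$ is incompressible, since $P_j$ could be isotoped off any compressing disc. By normal surface theory \cite{FO}, we may write the $P_j$ as sums of finitely many compatible essential surfaces. If $\chi_-(P_j)/|P_j\cap S|\to0$, the summands with $\chi=0$ account for almost all of the boundary. These are annuli and M\"obius bands, so their boundaries lie in the characteristic subsurface of $(N,S\cup T)$. As ending laminations fill, this subsurface contains a component of $S$. The components of $S$ are homeomorphic, so $N$ is an $I$-bundle with horizontal boundary in $S$. This is impossible, as $T\subset\partial N$.
\end{proof}

\subsection{The compressing case}

\begin{proof}[Proof of Proposition \ref{good} (both slopes compressing)]
If a meridian of $N(\alpha)$ on a quasi-Fuchsian side is both ends of an essential annulus in $N$, then $N(\alpha)$ has a lens space summand, and we use a reducing sphere instead. By Theorem \ref{wu}(i), meridians of $N(\mu)$ and $N(\gamma)$ cannot lie on the same quasi-Fuchsian side, or on two such sides and cobound an annulus in $N$. So Lemma \ref{key}, with $i=0$, leaves only one possibility. Both fillings are irreducible with $\PP$ incompressible, and the ending lamination $\ell$ of one side $S$ is a limit of meridians for both. We record two facts.

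(a) \emph{No sufficiently deep curve $c$ is disjoint from meridians of both fillings.} This follows from Theorem \ref{wu}(i) if the meridians lie in the same component of $S\setminus c$, and from Lemma \ref{key} otherwise.

(b) \emph{If small surfaces $E_j$ have boundaries converging to $\ell$, then $t(E_j)\to\infty$.} Otherwise, take minimal punctured representatives and $\partial$-compress them, each time keeping a punctured disc. After boundedly many steps the surfaces are $\partial$-incompressible and still deep. This contradicts Lemma \ref{linear}.

Fix a marking $m_0$ of $S$. Choose subsurfaces $F_j$ of least complexity such that $d_{F_j}(m_0,\ell)\to\infty$, allowing $F_j=S$. If they are proper, then $\partial F_j\to\ell$ by the bounded geodesic image theorem. For each filling, either some meridian misses $F_j$ or Theorem \ref{holes} applies.

If a meridian misses $F_j$, or if Theorem \ref{holes} gives a product $I$-bundle, then every curve in $F_j$ is disjoint from a meridian. In the second case we use a vertical disc. In all cases, some curve in $F_j$ is disjoint from a meridian. So by (a), for each filling, either Theorem \ref{holes}(i) holds or $F_j$ is the horizontal boundary of a twisted $I$-bundle.

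Choose a deep marking $m_j$ of $F_j$ on a hierarchy from $m_0$ to $\ell$, whose distances in $F_j$ from both ends tend to infinity. By the minimality of $F_j$, its distances from $m_0$ and $\ell$ in proper subsurfaces of $F_j$ are bounded. Identify $(F_j,m_j)$ with a fixed pair $(F,m)$. The two ends of the hierarchy then converge to distinct ending laminations $\ell^\pm$ on $F$. So do any curves at bounded distance from those ends.

If Theorem \ref{holes}(i) holds, there are meridians in $F$ converging to each of $\ell^\pm$. We claim that the shortest meridians $a_j\subset F$ have bounded length. If not, their Hausdorff limit crosses one of $\ell^\pm$, say $\ell^+$. Meridians near $\ell^+$ are then cut by $a_j$ into arcs of bounded length. Surgery along an outermost arc gives a meridian of length at most $|a_j|/2+O(1)$, a contradiction.

In the twisted case, the bundle involution $\theta_j$ moves both ends of the hierarchy, and hence $m$, a bounded distance in the curve complex of $F$. For proper $F'\subset F$ with boundary near $m$, the bounded geodesic image theorem shows that each end and its $\theta_j$-image have close projections to $F'$. So $d_{F'}(m,\theta_jm)$ is bounded. For the other $F'$, that theorem gives this bound directly. We may therefore take $\theta_j$ constant, and there are a vertical disc and a vertical annulus which meet $F$ in fixed arcs and curves.

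We now have discs $E_j\subset N(\gamma)$ and small surfaces $E_j'\subset N(\mu)$, with boundaries converging to $\ell$, such that $i(\partial E_j,\partial E_j')$ is bounded. Lemma \ref{key} contradicts (b).
\end{proof}

\subsection{The remaining cases}

\begin{proof}[Proof of Proposition \ref{good} (remaining cases)]
Suppose that neither slope is good. We may label them $\alpha,\beta$ so that $\beta$ is folded or cancelling, and $\alpha$ is compressing or equal to $\gamma$.

If $\beta$ is cancelling, let each $E_j'$ be an annulus joining the two aligned tori, and put $\lambda=0$. If $\beta$ is folded, take vertical annuli $E_j'$ such that $\partial E_j'/|\partial E_j'|$ converges to a measure $\lambda$ on the ending laminations. Minimal punctured representatives are incompressible and $\partial$-incompressible, so $t(E_j')\geq|\partial E_j'|/C$ by Lemma \ref{linear}. In either case, Lemma \ref{key} gives a contradiction once we find null small surfaces $E\subset N(\alpha)$, as in that lemma, with $i(\lambda,\partial E)$ arbitrarily small.

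Suppose that $\alpha$ is compressing. Spheres, and discs on $\PP$ or on quasi-Fuchsian sides, miss $\lambda$. Otherwise some ending lamination is a limit of meridians. Given a meridian $a$ on that side, the outermost arcs of the approximating meridians have bounded length, so they converge to an arc which does not cross $\lambda$. Surgery along it gives a meridian with at most half the $\lambda$-measure of $a$, and we iterate.

If $\alpha=\gamma$ is cancelling, let $E$ be an annulus of fibres joining the aligned tori. It is null, because $\psi(\gamma)=1$ and $\psi$ vanishes on both boundary curves.

Finally, suppose that $\alpha=\gamma$ is folded, with bundle involution $\theta$. There are vertical annuli whose boundary curves $c_j,\theta c_j$ are non-parallel and have representatives of bounded length in the thick part which exit the ends. For a product bundle, this follows from Theorem \ref{ends}(iv). For a twisted bundle, compare with the singly degenerate manifold having a $\theta$-invariant conformal boundary. There $\theta$ acts isometrically \cite{BCM}, and we take Bers curves on invariant pleated surfaces.

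Since $\psi(c_j)$ and $\psi(\theta c_j)$ tend to zero, these annuli are eventually null. To estimate $i(\lambda,c_j)$, take a very deep curve $a$ with $a/|a|$ near $\lambda$ on that side. A ruled homotopy from $a$ to its geodesic has area $O(|a|)$. For each $j$ in a prescribed finite range, it meets the representative of $c_j$ at least $i(a,c_j)$ times \cite[Section 3]{Bo}. By Lemma \ref{area}(ii), $\sum i(\lambda,c_j)$ converges along a subsequence. The same holds for $\theta c_j$.
\end{proof}

\section{Bounding the volume}\label{volsec}

Using Proposition \ref{cores}, choose an exhaustion by cores $N_0\subset N_1\subset\cdots$. We require $N_{i+1}$ to contain a neighbourhood of $N_i$ which includes every torus of $\partial Z^0$ meeting $N_i$, and whose radius is much larger than the non-cuspidal convex cores of the quasi-Fuchsian sides of $N_i$. We also require the convex cores of the quasi-Fuchsian sides of $N_{i+1}$ to miss this neighbourhood.

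\begin{proposition}\label{persist}
Suppose that $\alpha$ is good for three of these cores, relabelled $N_0,N_1,N_2$.
\begin{enumerate}
\item There is a $C$ such that, for large $n$, every map of a closed connected surface $P\to X_n(\alpha)$ induces the same homomorphism as a map whose area in the thick part of $X_n\setminus N_2$ is at most $C(\chi_-(P)+1)$.
\item Every essential loop in $Z^0$ which is far enough from $T$, relative to its length, is essential in $X_n(\alpha)$ for large $n$.
\end{enumerate}
\end{proposition}

\subsection{The filled cores}

Call a torus of $\partial Z^0\setminus T$ \emph{inner} if it meets $N_0$, and \emph{outer} otherwise. For $k\geq1$, let $B_k$ be $N_k(\alpha)$ with the inner tori filled along their $n$th filling slopes. It embeds in $X_n(\alpha)$ for large $n$. Let $S_i$ be the union of the quasi-Fuchsian sides of $N_i$. The \emph{cost} of a curve in $Z^0$ is its length outside the annular components of $\partial Z^0$.

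Consider the splitting of $N_k(\alpha)$ along the incompressible surface $S_0$. Curves in outer tori, and non-peripheral curves in $S_1$, have no powers conjugate into $S_0$. Each therefore fixes a single vertex of the Bass--Serre tree, and filling $T$ creates no new annuli ending on them. So the parts of $\PP$ in outer tori lie in Seifert pieces which are merely collars, and no non-peripheral curve of $S_1$ is conjugate into a $\mathbb Z^2$ subgroup. For large $n$, we deduce three properties.

(B1) Give each pared piece of $N_2(\alpha)$ the hyperbolic structure from Theorem \ref{ends}(iii). By Theorem \ref{ends}(iv), its degenerate ends are bi-Lipschitz to those of $Z^0$. By Lemma \ref{graph}, some of its tori bound solid tori in $B_2$ with long meridians. Fill these using the $2\pi$-theorem, changing the metric only deep in the cusps. The resulting negatively curved pieces, their remaining frontier, and the unfilled part of $\PP$ are $\pi_1$-injective in $B_2$.

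(B2) The surface $S_1$ is $\pi_1$-injective in $B_k$ for every $k\geq1$. Indeed, it is incompressible in the pared pieces of $N_1(\alpha)$. In a geometrically finite structure on such a piece, its convex core misses the deep parts of the rank two cusps, so it survives the filling. It follows that $B_2$ and the components of $N_k\setminus N_1$ bounded by $S_1$ are $\pi_1$-injective in $B_k$ for $k\geq2$.

(B3) Consider an essential loop in $N_k$ which lies outside the interior of $N_2$ and misses $T$ and the inner tori. It is essential in $B_k$ if it lies in an outer torus, or has cost less than a constant $\varepsilon$ independent of $k$, or is far from $T$ relative to its length. This follows from (B1) and (B2). In a degenerate end, we use that a null-homotopic loop in negative curvature bounds a disc within distance its length.

\subsection{Diagrams}

We allow a map of a surface to be changed by homotopy rel boundary and by redefining it on discs. A \emph{diagram} for $P\to X_n(\alpha)$ is a splitting $P=P_B\cup P_X$ along \emph{gluing curves} mapped to $\partial B_2$. Here $P_B$ maps to $B_2$, while $P_X$ maps to $X_n$ and contains $\partial P$. The cost of the diagram is the total cost of its gluing curves.

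\begin{lemma}\label{inside}
There is a constant $C_1$ such that the following holds for every $k\geq2$ and all large $n$. Let $P'\to B_k$ have boundary outside the interior of $B_2$. Let $y$ be $\chi_-(P')$ plus the cost of those boundary curves which do not lie in outer tori. Then $P'$ has a diagram of cost at most $C_1y$.
\end{lemma}

\begin{proof}
Regard boundary curves in outer tori as punctures. After a homotopy in the annuli of $\partial Z^0$, the other boundary curves cross $\partial S_1$ at most $O(y)$ times. Using (B2), remove circles and arcs of the preimage of $S_1$ which cut off discs or ideal monogons. By additivity of the Euler characteristic, the resulting pieces have total Gauss--Bonnet area $O(y)$.

Let $W$ be a component of $N_k\setminus N_1$ bounded by $S_1$. Straighten the pieces mapped to $W$, as in Lemma \ref{area}(i), in the cover of $Z$ corresponding to $W$. The curves and arcs on $S_1$ become geodesics, and they move only within the cusps and a fixed neighbourhood of the convex core of $S_1$. By the choice of $N_2$, the area near the lift of $\partial N_2\cap W$ is $O(y)$, apart from annular cusps and tori contained in $N_2$. By the coarea formula, we can cut along a parallel copy of the non-toroidal part of this lift, in curves of total cost $O(y)$. Retract the cover to $W$. The outer part of the surface now maps to $N_k\subset X_n$.

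The inner part $P''$ maps to the union of $B_2$ and the degenerate ends of $N_1$. Remove trivial curves bounding discs. By (B3), only $O(y)$ disc pieces remain, so $\chi_-(P'')=O(y)$. Cut $P''$ along the frontier of the pieces in (B1), and remove trivial circles. Apply Lemma \ref{area}(i) in each negatively curved piece, with $\mathcal H$ a slightly smaller copy of its cusps. Since the ends are bi-Lipschitz, the total area outside $\mathcal H$ is $O(y)$. By the coarea formula again, we can cut along the degenerate sides of $N_1$ and the outer tori of $N_2$ at cost $O(y)$. What is cut off maps to $N_k$ after a retraction, and the rest maps to $B_2$. None of the constants depends on $k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{persist}]
Let $P$ be a closed connected surface, or a disc bounded by a fixed loop as in (ii). Put $x=\chi_-(P)+\operatorname{length}(\partial P)+1$. Let $c$ be the infimal cost of a diagram, and take a diagram of cost at most $c+1$. After removing trivial gluing curves, every disc piece has boundary of cost bounded below, by (B3). Hence $\chi_-(P_X)=O(c+x)$.

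Apply Lemma \ref{area}(i) to $P_X$ in $X_n$, with $\mathcal H$ the tubes corresponding to the annular cusps which meet $N_2$. The area of $P_X$ outside $\mathcal H$ becomes at most $C_2(c+x)$.

Let $r$ be the distance from $N_2$ in the path metric of $Z^0$ with its boundary tori collapsed. Given a large $R$, choose $k$ with $\{r\leq2R\}\subset N_k$, and take $n$ large. By the coarea formula, there is an $R'\in[R,2R]$ such that $P_X$ meets $\{r=R'\}$ in length at most $2C_2(c+x)/R$. Let $P'$ consist of $P_B$ and the part of $P_X$ mapped to $\{r\leq R'\}$, the inner tubes or the cusp $T$. Then $P'$ maps to $B_k$. After adjusting the outer tori, its boundary curves on those tori have total length $O(c+x)$. Its other new boundary curves have total cost $O((c+x)/R)$.

If a new curve is null-homotopic in $N_k$ and bounds a disc in $P$, remove it by redefining the map on that disc. The boundary of each remaining innermost disc is essential in $N_k$, but trivial in $X_n$ or in $B_k$. By (B3) and geometric convergence, it either has cost at least $\varepsilon$ and does not lie in a torus, or is a multiple of a filling slope. The filling slopes become long. So for large $n$ there are at most $C_3(c+x)/R$ such discs, with $C_3$ independent of $R$. In particular, $\chi_-(P')\leq x+C_3(c+x)/R$.

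Lemma \ref{inside} now gives a new diagram for $P$, so
\[c\leq C_4\left(x+\frac{c+x}{R}\right)\]
with $C_4$ independent of $R$. Taking $R>2C_4$ yields $c=O(x)$, and the area bound for $P_X$ proves (i).

For (ii), suppose that the loop bounds a disc in $X_n(\alpha)$ for infinitely many $n$. Then $c$ is bounded, so we may take $R>C_3(c+x)$. No innermost discs remain, and so $P'=P$. The loop is then trivial in $B_k$, contradicting (B3).
\end{proof}

\subsection{Proof of Theorem \ref{volume}}

By Lemma \ref{thin}, there are bouquets $G_1,G_2,\dots$ of two non-commuting loops of bounded length in the thick part of $Z$, which leave every compact set. Since $X_n(\mu)=\sphere$, Proposition \ref{persist}(ii) shows that $\mu$ is good for at most two of the cores. By Proposition \ref{good}, the slope $\gamma$ is good for all the others. So Proposition \ref{persist} applies to $Y_n$.

Closed quasi-Fuchsian surfaces are ubiquitous in $M$: any two planes of $\mathbb H^3$ at positive distance are separated by a lift of one \cite{KM,CF}. By compactness, there are finitely many such surfaces $P_1,\dots,P_s$ whose limit circles separate the endpoints of every geodesic through the thick part. These surface groups are convex cocompact, so this persists in $Y_n$ for large $n$. Thus a loop in $Y_n$ which misses homotopic copies of all the $P_i$ is trivial or homotopic to a power of a filling core.

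By Proposition \ref{persist}(i), we can homotope the $P_i$ to have bounded area in the thick part of $X_n\setminus N_2$. By Lemma \ref{area}(ii), among sufficiently many distant bouquets there is one which can be homotoped off all of them, for infinitely many $n$. Its image in $\pi_1(Y_n)$ consists of conjugates of powers of the cores, and so is abelian. The commutator of its two loops contradicts Proposition \ref{persist}(ii). \qed

\section{Characterising slopes}\label{charsec}

\subsection{The genus estimate}

We use the grading shifts in the mapping cone, as in \cite{Gai,McT}.

\begin{proof}[Proof of Proposition \ref{genus}]
Put $Y=\sphere_{K'}(p/2)$. For $0\leq i<p$, the group $HF^+(Y,i)$ is the kernel of a surjection $\bigoplus A_j\to\bigoplus B_j$, summed over $j\equiv i\bmod p$ \cite{OS,NW}. Here $A_j=H_*(A^+_{\lfloor j/2\rfloor}(K'))$ and $B_j$ is a tower. The components of the map are surjections $v\colon A_j\to B_j$ and $h\colon A_j\to B_{j+p}$ of degree $-1$. The lowest grading $b(j)$ of $B_j$ satisfies
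\[b(j+p)-b(j)=2\lfloor j/2\rfloor,\qquad d(Y,i)=b(i)+1-2\max\{V_{\lfloor i/2\rfloor},V_{\lceil(p-i)/2\rceil}\}.\]
So $d(Y,i)-b(i)$ changes by at most $2$ between cyclically consecutive values of $i$.

Write $j=2g(K')-2=i+ps$, and suppose that $s\geq1$. By genus detection, $v$ has a non-zero homogeneous element in its kernel on $A_j=A_{j+1}$. Using the surjectivity of $v$, extend its two copies to the right to obtain classes $\xi,\xi'\in HF^+(Y)$. These are non-zero in $HF_{\rm red}(Y)$. Indeed, an element of the infinite tower which vanishes at the index in $[0,p)$ vanishes at all later indices. Measured from the respective correction terms, the gradings of $\xi$ and $\xi'$ differ by at least
\[2\,\#\{0\leq r<s:i+pr\text{ is odd}\}-2\geq s-3.\]
But $Y\cong\sphere_K(p/2)$ with $p$ large, so each $HF^+(Y,i)$ is one of finitely many relatively graded modules depending only on $K$. Hence $s$ is bounded.
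\end{proof}

\subsection{Reduction to hyperbolic knots}

Suppose that Theorem \ref{main} fails. By the case $|q|\geq3$ \cite{Mc}, and after mirroring, there are knots $K_n\neq K$ and odd $p_n\to+\infty$ with
\[Y_n=\sphere_K(p_n/2)\cong\sphere_{K_n}(p_n/2).\]
Call this a \emph{bad family}. By \cite{KMOS,McT,So}, the knot $K$ is non-trivial and not a torus knot, and none of the knots is composite. So the outermost JSJ piece $M$ of $\sphere_K$ is hyperbolic or a cable space \cite{Bu}.

For large $n$, the filling $M(p_n/2)$ is a JSJ piece of $Y_n$, and $Y_n$ is not a surgery on a torus knot. The surgery core is a geodesic of length tending to zero, or an exceptional fibre of order tending to infinity. It is the only such curve in any JSJ piece. By the knot complement theorem \cite{GL89}, we obtain the following for large $n$.

($\dagger$) \emph{If $Y_n$ is surgery on a knot $J_n$ whose core is also such a curve, then $J_n=K$ and the slope is $p_n/2$.}

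The next lemma excludes the swapping of JSJ pieces studied in \cite{So,SW}.

\begin{lemma}\label{swap}
For large $n$, a knot exterior in $Y_n$ whose boundary is incompressible in $Y_n$ can be isotoped off $M(p_n/2)$.
\end{lemma}

\begin{proof}
Otherwise some torus $T'\subset\partial M$ bounds a knot exterior containing $M(p_n/2)$. Let $W$ be the part of $\sphere_K$ between $\partial\sphere_K$ and $T'$. There are slopes $m_n$ on $T'$ with $W(p_n/2,m_n)=\sphere$.

If $m_n$ is constant, then $W(m_n)$ has infinitely many $\sphere$ fillings and so is a solid torus. These fillings are at distance one from their limit, whereas $\Delta(p_n/2,1/0)=2$. So we may assume that the $m_n$ are distinct.

If $M$ is hyperbolic, then so is $M(p_n/2,m_n)$, which is impossible. If $M$ is the $(r,s)$-cable space, then $M(m_n)$ must be a solid torus. Its meridian has distance $s$ from the fibre and distance one from $p_n/2$. So $p_n-2rs$ divides $2s\pm1$, which fails for large $n$.
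\end{proof}

\begin{lemma}\label{cable}
For large $n$, the knot $K_n$ is not a cable.
\end{lemma}

\begin{proof}
Suppose that $K_n=C_{r,s}(J)$ with $s\geq2$, and put $m=|p_n-2rs|$. If $m>1$, Lemma \ref{swap} identifies the filled cable space with $M(p_n/2)$. Then $K$ is an $(r_0,s_0)$-cable and $\{s,m\}=\{s_0,p_n-2r_0s_0\}$. By ($\dagger$), we have $m=s_0$ and $s=p_n-2r_0s_0$. But then $m\geq2s-p_n\to\infty$, a contradiction.

If $m=1$, then $Y_n\cong\sphere_J(p_n/2s^2)$, and the same surgery on the unknot is $\sphere_{T_{r,s}}(p_n/2)$ \cite{Go}. By \cite{NW}, the sum of the correction terms of $Y_n$ is at most that of $\sphere_{T_{r,s}}(p_n/2)$. The formula for $d$ above then bounds $V_0(T_{r,s})$ in terms of $K$. So $T_{r,s}$ has bounded genus, which forces $r=1$ and $s=(p_n\pm1)/2$. The core of the surgery on $J$ is now a short geodesic or a fibre of high order, contradicting ($\dagger$).
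\end{proof}

\begin{lemma}\label{hyperbolic}
There is a bad family in which $K$ and all the $K_n$ are hyperbolic, and $p_n/2$ has bounded length on $K_n$.
\end{lemma}

\begin{proof}
By Lemma \ref{cable}, the outermost piece $X_n$ of $\sphere_{K_n}$ is hyperbolic. By ($\dagger$), the slope has bounded length on it. The companion exteriors attached to $X_n$ have incompressible boundary in $Y_n$, by Theorem \ref{wu}(i). By Lemma \ref{swap}, they lie in $\sphere_K$. Up to homeomorphism, $\sphere_K$ contains finitely many such collections, so we may assume that the collection is fixed.

Replace each companion exterior $\sphere_J$ by a solid torus with meridian $\lambda_J-j\mu_J$, where $j>0$ depends on $J$. On both sides this amounts to twisting along an unlink. We obtain knots $K'$ and $K_n'$ in $\sphere$ with homeomorphic half-integer surgeries. Both slopes are at least $p_n/2$, so by homology they are equal.

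The number of slopes below a given normalised length is universally bounded. We may therefore fix the integers $j$ so that these fillings of $X_n$ are as long as we like, for infinitely many $n$. Then $K_n'$ is hyperbolic and its slope still has bounded length \cite{HK,BB}. In particular $K_n'\neq K'$ for large $n$. So we may assume that the $K_n$ are hyperbolic.

If $K$ is a satellite, then $Y_n$ is toroidal, so $K_n$ is an Eudave-Mu\~noz knot \cite{GL04}. These knots are closures of positive or negative braids \cite{EM}, so the Conway coefficient satisfies $a_2(K_n)\geq g(K_n)$ \cite{VB}. Since $a_2(K_n)=a_2(K)$ \cite{BL}, the genus is bounded. The length of $p_n/2$ then tends to infinity \cite[Section 2.1]{Mc}, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Take a bad family as in Lemma \ref{hyperbolic}. By Proposition \ref{genus} and Theorem \ref{volume}, the $K_n$ have bounded volume. So their exteriors are fillings of a fixed finite-volume hyperbolic manifold $N$ along distinct slopes on all cusps except one, $T$. As in Section \ref{limit}, we have fixed slopes $\mu,\gamma$ on $T$ with $\Delta(\mu,\gamma)=2$, and a class $\psi$. At least one cusp is filled, since $p_n\to\infty$.

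Suppose that at least two cusps are filled. If $N(\gamma)$ is reducible, or has a Seifert piece with two aligned tori, then Theorem \ref{sutured} applies with $\alpha=\gamma$. In the second case we use $\psi$, as in Section \ref{goodsec}. It follows that $N(\mu)$ has no essential sphere, disc, annulus or torus, and so is hyperbolic. This is impossible, since it has long fillings equal to $\sphere$.

Lemma \ref{graph} therefore applies to the graph manifold part of $N(\gamma)$. As $Y_n$ is hyperbolic with just one short geodesic, $N(\gamma)$ has a single hyperbolic piece, and this piece is $\sphere_K$. The rest becomes a solid torus with meridian $p_n/2$. These meridians are at distance two from their limit. By Lemma \ref{graph}, only one cusp was filled, a contradiction.

So exactly one cusp is filled. Then $N(\mu)$ has infinitely many $\sphere$ fillings and is a solid torus. Thus $N(\gamma)$ is a non-integer surgery on a hyperbolic knot in a solid torus. It is irreducible \cite{Sc90}, and if it is toroidal then it is a graph manifold \cite[Appendix]{GL04}. Since its fillings $Y_n$ are hyperbolic, $N(\gamma)$ is hyperbolic. Drilling out the short geodesic of $Y_n$ identifies $N(\gamma)$ with $\sphere_K$, and we may assume that this identification does not depend on $n$.

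The core of the $\gamma$-filling is now a fixed curve in $\sphere_K$, homologous to $w\mu_K$ for a fixed integer $w$. In $H_1(Y_n)$, the meridian of $K_n$ is twice this core, up to sign. The meridians of $K$ and $K_n$ both have self-linking number $-2/p_n$. Hence $4w^2\equiv1\pmod{p_n}$, which is impossible for large $n$. \qed

\end{document}
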